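# Change of variable formulas for the KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h(x,t)$ be the KPZ fixed point, started from an arbitrary profile. For fixed $x$, the process $X(t)=h(x,t)$ has third order scaling and is not Gaussian. We show that the midpoint Riemann sums for $\int g'(X)\,dX$ converge, and that the limit obeys a change of variable formula with a cubic correction. The error, magnified by $n^{1/6}$, converges to an Itô integral against a Brownian motion independent of $h$. We also prove the space–time formula $\partial_tg(h)=\frac14g'(h){:}(\partial_xh)^2{:}+\frac1{12}g'''(h)$. Here the product is a limit of mollified products, and the constant $\frac1{12}$ is the same for all even mollifiers.

## 1. Introduction

The correction term in a change of variable formula records how the underlying process scales. Second order scaling gives the Riemann integral in Itô's formula. Burdzy and Swanson [3] showed that fourth order scaling can give an Itô integral against a new, independent Brownian motion. Their process solves the additive stochastic heat equation, the Gaussian scaling limit of random growth in one dimension.

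The nonlinear scaling limit of random growth is the KPZ fixed point [15], which has third order scaling. It is not Gaussian, and the field that drives it is not an adapted function of a white noise [14]. Neither Hermite expansions nor Itô calculus is available for its evolution. In this paper we prove two change of variable formulas for it.

Let $\mathcal L$ be the directed landscape [6]. The KPZ fixed point can be written [17] as
$$h(x,t)=\sup_y\{h_0(y)+\mathcal L(y,0;x,t)\}.\tag{1.1}$$
We allow any upper semicontinuous $h_0\not\equiv-\infty$ with $h_0(y)\le C(1+|y|)$. This includes the flat profile and the narrow wedge.

Fix $x$ and $t_0>0$, and put $X(t)=h(x,t)$ and $t_j=t_0+j/n$. The midpoint sums of [3] are
$$I_n(g,t)=\sum_{j=1}^{\lfloor n(t-t_0)/2\rfloor}g(X(t_{2j-1}))\bigl(X(t_{2j})-X(t_{2j-2})\bigr).$$
For $g\in C^\infty(\mathbb R)$, we show that $I_n(g',t)$ converges uniformly on compacts in probability (ucp). Its limit satisfies
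$$g(X(t))=g(X(t_0))+\int_{t_0}^tg'(X)\,dX-\frac{\mu_3}{12}\int_{t_0}^tg'''(X(s))\,ds,\tag{1.2}$$
where $\mu_3$ is the third moment of the Baik–Rains distribution [1]. The Itô correction appears at the next order:
$$n^{1/6}\Bigl(\int_{t_0}^tg'(X)\,dX-I_n(g',t)\Bigr)\to\frac\kappa2\int_{t_0}^tg''(X(s))\,dW(s).\tag{1.3}$$
The convergence is stable in law in the Skorokhod space. The process $W$ is a standard Brownian motion independent of $\mathcal L$, and $\kappa>0$ is a universal constant.

The second formula expresses the change of $g(h)$ through the spatial profile alone. Let $\rho$ be an even probability density of bounded variation, and $\nu$ an even probability measure, both supported in $[-1,1]$. With $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$, set
$$h^\varepsilon(x,t)=\int h(x+\varepsilon y,t)\,\nu(dy),\qquad Q_\varepsilon=\bigl(\partial_x(\rho_\varepsilon*h)\bigr)^2-2\varepsilon^{-1}\|\rho\|_{L^2}^2.$$
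We show that
$$g(h(x,t))=g(h(x,t_0))+\frac14\lim_{\varepsilon\to0}\int_{t_0}^tg'(h^\varepsilon)Q_\varepsilon\,ds+\frac1{12}\int_{t_0}^tg'''(h(x,s))\,ds.\tag{1.4}$$
The limit holds ucp after integration in $x$ against any bounded function of compact support. Our main result (Corollary 6.2) consists of (1.2)–(1.4).

Formula (1.4) contains no noise and no viscosity. Its last term is absent for smooth solutions of $\partial_th=\frac14(\partial_xh)^2$, so the ordinary chain rule fails by an explicit amount. The constants $\frac14$ and $\frac1{12}$ are those of the KP equation which Quastel and Remenik [22] derived for the distribution functions of $h$. Here they occur in an identity between sample paths.

For Brownian initial data and periodic $g$, the error in (1.4) is at most $\varepsilon^{1/4-o(1)}$. We expect that the error times $\varepsilon^{-1/4}$ converges to a white noise integral, but we do not prove this. We also have no closed expression for $\kappa$.

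Both formulas rest on Theorem 3.1. It says that a bounded observable on a window of length $\varepsilon$, centered given the heights at the ends of the window, has an influence of only $\varepsilon^{3/2-o(1)}$ after unit time. A maximizer in (1.1) falls in the window with probability about $\varepsilon$. We gain a further $\varepsilon^{1/2}$ by undoing its effect with a Cameron–Martin shift.

Several ideas come from earlier work. Formulas in law for other Gaussian processes are in [18, 19], and a calculus for processes with cubic variation is in [9]. Comparison with stationary solutions is used as in [2], and transfer between initial data as in [5]. Lemma 4.1 is a continuum form of an identity of Rains [23] and of Emrah, Janjigian and Seppäläinen [8]. The martingale approximation follows [12, 16].

Theorem 3.3 plays the role of the second order Boltzmann–Gibbs principle of Gonçalves and Jara [11]. For the KPZ *equation*, a constant with the same origin as our $\frac1{12}$ arises in the Cole–Hopf transform of the mollified solution [10, 13]. Those proofs use the symmetric part of the generator, which disappears in the scaling limit.

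The closest work on the fixed point is the preprint [25], which gives a weak formulation of the inviscid Burgers equation for its slope. The linear case $g(y)=y$ of (1.4) is a statement of that kind, and we claim no priority for it. To our knowledge, (1.2), (1.3) and the nonlinear formula (1.4) are new.

## 2. Preliminaries

Constants $C,c>0$ may change between occurrences. We write $a\lesssim b$ if $a\le C_\eta\varepsilon^{-\eta}b$ for every $\eta>0$. A quantity is *negligible* if it is $O(\varepsilon^q)$ for every $q$. In Sections 2 and 3, $K=\log(1/\varepsilon)$.

Let $B$ be a two-sided Brownian motion with $EB(x)^2=2|x|$, independent of $\mathcal L$. Until Corollary 6.2 we take $h_0=B$. We write $h_t=h(\cdot,t)$ and $S(y,x)=\mathcal L(y,0;x,1)$. The $\sigma$-field $\mathcal F_t$ is generated by $h_0$ and the landscape on $[0,t]$.

### 2.1. Tools for the directed landscape

**(L1)** [6, 7]. The landscape is continuous, is independent over disjoint time intervals, and satisfies the metric composition law. Its law is invariant under translations, reflection of space, reversal of time, and the scaling of height, space and time by $q,q^2,q^3$. The field $S(y,x)+(x-y)^2$ is stationary on $\mathbb R^2$. For $y<y'$, the difference $S(y',x)-S(y,x)$ is nondecreasing in $x$. Hence the leftmost and rightmost maximizers in (1.1) are nondecreasing in $x$.

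By [6, Corollary 10.7], for $0<t\le T$,
$$|\mathcal L(y,0;x,t)+(x-y)^2/t|\le\mathfrak c\log^2(2+|x|+|y|),\qquad Ee^{c\mathfrak c^{3/2}}<\infty.\tag{2.1}$$
Comparing the value at $y$ in (1.1) with the value at $x$ gives, for $1\le t\le3$,
$$P(\text{some maximizer has }|y-x|>M)\le Ce^{-cM^2},\qquad Ee^{p|h_t(x)-h_0(x)|}\le C_p.\tag{2.2}$$
These bounds persist if a deterministic 2-Lipschitz function is added to $B$.

**(L2)** [14]. The strong mixing coefficient between $\{S(y,x):x,y\le0\}$ and $\{S(y,x):x,y\ge M\}$ is at most $Ce^{-cM^3}$.

**(L3)** [4, Theorem 2.1]. Brownian motion of variance 2, with any drift, is invariant up to an additive constant. Let $B_-,B_+$ be independent such motions with drifts $-2\theta,2\theta$, where $\theta>0$. Put
$$\Lambda(y)=\sup_{z\le y}(B_+-B_-)(z),\qquad\ell^-=B_-,\qquad\ell^+=B_-+\Lambda-\Lambda(0).$$
Then the pair $(\ell^-,\ell^+)$ is jointly invariant, up to additive constants, and $\ell^+$ has the law of $B_+$. The variable $\Lambda(0)$ is exponential with rate $2\theta$. By the Brownian Burke theorem [20], it is independent of $\ell^+|_{(-\infty,0]}$.

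**(L4)** Up to a common additive constant, $(h_0,h_t)$ has the law of $(-h_t,-h_0)$. Indeed, the time reversal of stationary TASEP at density $1/2$ is TASEP with opposite jumps. The identity therefore holds for its height function, and it passes to the scaling limit of [15].

**(L5)** [24]. For every initial profile allowed in (1.1) and every $t>0$, the law of $h_t-h_t(0)$ on a compact interval is absolutely continuous with respect to that of $B$.

**Lemma 2.1.** *The objects in (L3), with $\theta=3K$, can be realized so that they and $S$ are jointly independent of $h_0$, and so that on an event $\Omega_0$ with negligible complement,*
$$\ell^-(y')-\ell^-(y)\le S(y',x)-S(y,x)\le\ell^+(y')-\ell^+(y)\tag{2.3}$$
*for all $-1\le y\le y'\le1$ and $|x|\le K$.*

*Proof.* Take an independent copy $(f^-,f^+)$ of the invariant pair. Let $\ell^\pm(y)=\max_z\{S(y,z)+f^\pm(z)\}$, recentered at $0$. By (L1) and (2.2), outside a negligible event all maximizers for $|y|\le1$ satisfy $\pm z\ge K$. The monotonicity in (L1) then gives (2.3). Finally, sample $B_\pm$ from their conditional law given $\ell^\pm$. ∎

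For $\varepsilon\le w\le1$, let $E_w=\Omega_0\cap\{\Lambda(w)=\Lambda(-w)\}$. On $E_w$, the functions $\ell^\pm$ agree on $[-w,w]$ with a single function $\ell$, and
$$S(y,x)=S(0,x)+\ell(y),\qquad|y|\le w,\ |x|\le K.\tag{2.4}$$
If $\Lambda(w)>\Lambda(-w)$, then $\Lambda(0)\le\max_{[-w,w]}(B_+-B_-)$. So, up to a negligible event,
$$E_w^c\subset H_w:=\{\Lambda(0)\le13K\sqrt w\},\qquad P(H_w)\lesssim\sqrt w.\tag{2.5}$$
For $w\ge1$, the complement of $H_w$ is negligible.

### 2.2. Tools for observables

A *$\lambda$-observable* is a measurable $G:C(\mathbb R)\to\mathbb C$ such that $G(f+a)=e^{i\lambda a}G(f)$ for constants $a$. Put
$$\|G\|_p=(E|G(B)|^p)^{1/p},\qquad\langle G,F\rangle=EG(B)\bar F(B),\qquad P_tG(f)=E[G(h_t)\mid h_0=f].$$
By (L3), $P_t$ is a contraction semigroup in each of these norms. With $\check G(f)=G(-f)$, (L4) gives
$$\langle P_tG,F\rangle=\langle\check G,P_t\check F\rangle.\tag{2.6}$$

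For a compact interval $I$, let $\Pi_IG$ be the average of $G$ over new Brownian increments outside $I$. Let $R_IG$ be its average over a new Brownian bridge on $I$. These operators are commuting orthogonal projections, and contractions in every $L^p$. We write $\Pi_M,R_M$ when $I=[-M,M]$. We call $G$ *centered on $I$* if $\Pi_IG=G$ and $R_IG=0$. It is then centered on every larger interval.

**Lemma 2.2.** *If $G$ is centered on $[-2,2]$, $|G|\le1$ and $M\ge4$, then*
$$\|P_1G-(1-R_M)\Pi_MP_1G\|_p\le C_pe^{-c_pM^2}.$$

*Proof.* By boundedness we may take $p=1$. Two profiles which agree on $[-M,M]$ have the same evolution on $[-2,2]$, unless a maximizer for $x=\pm2$ leaves $[-M,M]$. Thus (2.2) bounds $\|(1-\Pi_M)P_1G\|_1$.

Next let $F=R_MF$ and $|F|\le1$. Resampling the initial bridge on $[-2,2]$ does not change $h_1$ outside $(-M,M)$, unless a maximizer for $x=\pm M$ is displaced by at least $M-2$. Since $\check G$ is centered, $|\langle\check G,P_1\check F\rangle|\le Ce^{-cM^2}$. By (2.6) and duality, this bounds $\|R_MP_1G\|_1$. ∎

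**Lemma 2.3.** *Let $G_1,\dots,G_n$ be $\lambda$-observables centered on intervals, each of which meets at most $N$ of the others. For $p\ge2$,*
$$\Bigl\|\sum G_k\Bigr\|_p\le C_p(N+1)\bigl(n^{1/2}\max\|G_k\|_2+n^{1/p}\max\|G_k\|_p\bigr).$$

*Proof.* Split the family into $N+1$ classes with disjoint intervals. Given the path outside the intervals of a class, its terms are independent and have mean zero. The Marcinkiewicz–Zygmund inequality bounds their sum by $C_p\|\sum|G_k|^2\|_{p/2}^{1/2}$. The moduli $|G_k|$ are functions of disjoint sets of increments, so they are independent, and Rosenthal's inequality applies. ∎

For $\xi_1-\xi_2=\lambda$, let $F_M(f)=\exp(i\xi_1f(-M)-i\xi_2f(M))$.

**Lemma 2.4.** *Suppose that $M\ge1$, $\|G\|_2\le1$, and $|\langle G,F_M\rangle|\le a$ whenever $|\xi_1|,|\xi_2|\le1$. Then $\|R_{2M}\Pi_MG\|_1\le C(Ma+e^{-cM})$.*

*Proof.* Write $R_{2M}\Pi_MG=e^{i\lambda f(-2M)}\psi(s)$, where $s=f(2M)-f(-2M)$ has the centered Gaussian density $\gamma$ of variance $8M$. Then
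$$\int\psi(s)\gamma(s)e^{i\xi_2s}\,ds=\langle\Pi_MG,F_{2M}\rangle=e^{-M(\xi_1^2+\xi_2^2)}\langle G,F_M\rangle.$$
Fourier inversion gives $|\psi\gamma|\le C(a+e^{-cM})$. Use this on $|s|\le M$, and the Cauchy–Schwarz inequality on $|s|>M$. ∎

## 3. Decay of centered observables

In this section $|\lambda|\le1$.

**Theorem 3.1.** *If $G$ is centered on $I=[-\varepsilon,\varepsilon]$ and $|G|\le1$, then $\|P_1G\|_1\lesssim\varepsilon^{3/2}$.*

*Proof.* By Lemma 2.2, (2.6) and duality, it suffices to bound $\langle G,P_1F\rangle$ when $|F|\le1$ and $F$ depends only on $[-K,K]$. Let $f=B-B(-1)$, and obtain $f'$ by resampling the bridge on $I$. Let $h_1,h_1'$ be their evolutions under the same $S$. Since $G$ is centered,
$$\langle G,P_1F\rangle=E\bigl[G(f)\bigl(\bar F(h_1)-\bar F(h_1')\bigr)\bigr].\tag{3.1}$$
Put $\delta=K\sqrt\varepsilon$. Let $\Omega_1$ be the event that $f,f',\ell^-,\ell^+$ oscillate by at most $\delta$ on $I$. Its complement is negligible, and $|f-f'|\le2\delta$ on $\Omega_1$.

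*Step 1: near maximizers.* Let $\Gamma=f-f(0)+\ell^-$ on $[0,1]$ and $\Gamma=f-f(0)+\ell^+$ on $[-1,0]$. Its two halves are Brownian motions of variance 4 with drifts of size $6K$. By (L3), the two halves and $\Lambda(0)$ are independent. Define
$$N=\Bigl\{\max_{[-1,1]}\Gamma\le6\delta\Bigr\},\qquad T_w=\Bigl\{\max_{w/2\le|y|\le w}\Gamma(y)\ge-2\delta\Bigr\}.$$
By (2.3), $\Gamma(y)\le f(y)+S(y,x)-f(0)-S(0,x)$. Thus, on $\Omega_0$,
$$f(0)+S(0,x)\ge h_1(x)-6\delta\ \text{ for some }|x|\le K\quad\Longrightarrow\quad N.\tag{3.2}$$

A half of $\Gamma$ stays below $a$ for a time $u\le1$ with probability at most $CKa/\sqrt u$. We claim that
$$P(N)\lesssim\varepsilon,\qquad P(N\cap T_w)\lesssim\varepsilon^{3/2}w^{-1/2}.\tag{3.3}$$
The first bound is immediate. For the second, apply the Markov property to the half on which $T_w$ occurs. Staying below $6\delta$ until $w/4$ has probability $\lesssim\delta/\sqrt w$. Given this part of the path, the maximum on $[w/2,w]$ has density at most $C/\sqrt w$. It lies in $[-2\delta,6\delta]$ with probability at most $C\delta/\sqrt w$. Outside a negligible event we then have $\Gamma(w)\ge-CK\sqrt w$, so staying below $6\delta$ afterwards has probability $\lesssim\sqrt w$. The other half contributes a factor $\lesssim\delta$. This proves (3.3).

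*Step 2: choice of scale.* Let $w_0=K^4\varepsilon$. If $h_1(x)\ne h_1'(x)$, the larger of the two has a maximizer in $I$. For $|x|\le K$, on $\Omega_0\cap\Omega_1$, this implies $N$ by (3.2). Hence $E_{w_0}^c$ contributes to (3.1) at most $2P(N)P(H_{w_0})\lesssim\varepsilon^{3/2}$, apart from a negligible term.

For $w=2^jw_0\le1$, let $A_w=E_w\setminus E_{2w}$, with $A_w=E_w$ for the largest $w$. These $O(K)$ events partition $E_{w_0}$, and $A_w\subset H_{2w}$ up to a negligible event. We now fix $w$.

*Step 3: a shift.* On $A_w$, put
$$m=\max_{|y|\le w/2}(f+\ell),\qquad m'=\max_{|y|\le w/2}(f'+\ell),\qquad r=\max_{w/2\le|y|\le w}(f+\ell).$$
Let $o(x)=\max_{|y|\ge w}\{f(y)+S(y,x)\}-S(0,x)$ and $m_*=\min_{|x|\le K}o(x)$. By (2.4), for $|x|\le K$,
$$h_1(x)=S(0,x)+\max\{o(x),m,r\},$$
and likewise for $h_1'$ with $m'$. Therefore $\bar F(h_1)-\bar F(h_1')=\psi(m\vee r)-\psi(m'\vee r)$, where $\psi$ is determined by $o$ and $S$, satisfies $|\psi|\le2$, and vanishes on $(-\infty,m_*]$. This difference equals
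$$\bigl[\psi(m)1_{m>r}-\psi(m')1_{m'>r}\bigr]+\psi(r)\bigl[1_{m\le r}-1_{m'\le r}\bigr].\tag{3.4}$$

Put $\Delta=m-m'$. We may restrict to $A=A_w\cap\Omega_1\cap\{\Delta\ne0\}$. There $|\Delta|\le2\delta$. Also $m-4\delta\le f(0)\le m$, because the larger of $m,m'$ is attained in $I$. Let $V=\{m\ge(r\vee m_*)-2\delta\}$. Applying (3.2) at a minimizer of $o$, we see that on $A$,
$$V\subset N,\qquad\{|m-r|\le2\delta\}\subset T_w.\tag{3.5}$$
The second term of (3.4) vanishes unless both events on the left occur.

For the first term, let $\chi$ equal $1$ on $[-w/2,w/2]$, vanish off $[-w,w]$, and be linear in between. Let $Z=(w/4)\int\chi'\,df$. It is Gaussian with variance $w/2$ and is independent of
$$\mathcal G=\sigma(f-Z\chi,\ f'-Z\chi,\ S,\ B_-,\ B_+).$$
The event $A$ and the objects $\Delta,\psi,m_*$ are $\mathcal G$-measurable. Given $\mathcal G$ and $Z=z$, we have $m(z)=m(0)+z$ and $m'(z)=m(z-\Delta)$. The function $r(z)$ is 1-Lipschitz, and $G(f)=e^{i\lambda z}G(f-Z\chi)$.

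Let $q(z)=(\pi w)^{-1/2}e^{i\lambda z-z^2/w}$. Translate $z$ by $\Delta$ in the part containing $m'$. The conditional contribution of the first term of (3.4) is then at most
$$\int|\psi(m(z))|\,\bigl|q(z)1_{m(z)>r(z)}-q(z+\Delta)1_{m(z)>r(z+\Delta)}\bigr|\,dz.$$
The integrand vanishes off $V$. On $V$ it is at most
$$2|q(z)-q(z+\Delta)|+2|q(z)|1_{|m(z)-r(z)|\le2\delta}.$$
Since $w\ge w_0$, we have $|q(z)-q(z+\Delta)|\le CK^2\sqrt{\varepsilon/w}\,|q(z)|$ for $|z|\le K\sqrt w$. The other values of $z$ contribute negligibly.

By (3.3), (3.5) and the independence in Step 1, the contribution of $A_w$ to (3.1) is
$$\lesssim\sqrt w\,\bigl(\sqrt{\varepsilon/w}\,P(N)+P(N\cap T_w)\bigr)\lesssim\varepsilon^{3/2}.$$
Summing over $w$ completes the proof. ∎

**Corollary 3.2.** *Under the same hypotheses, $\|P_1G\|_2\lesssim\varepsilon^{7/8}$. Moreover, the stationary process $h_t-h_t(0)$ is mixing.*

*Proof.* Let $G_0$ be a 0-observable depending only on $I$, with $|G_0|\le1$ and mean zero. Apply Lemma 2.1 with the two variables of $S$ exchanged. On $E_\varepsilon$, the increments of $h_1$ on $I$ are those of $\ell^-$, unless a maximizer leaves $[-K,K]$. Both $E_\varepsilon$ and $\ell^-$ are independent of $h_0$. On $I$, the law of $\ell^-$ is within $CK\sqrt\varepsilon$ of that of $B$ in total variation. So (2.2) and (2.5) give $\|P_1G_0\|_p\lesssim\sqrt\varepsilon$ for every $p$. Mixing follows by scaling and the density of local observables.

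Now write $G=e^{i\lambda f(-\varepsilon)}G_0$ and take $s=\varepsilon^{3/4}$. Then
$$\|P_1G\|_p\le\|P_sG\|_p\le\|P_sG_0\|_p+C_ps^{1/3}\lesssim\varepsilon^{1/4}.$$
Interpolate with Theorem 3.1 and let $p\to\infty$. ∎

**Theorem 3.3.** *Let $G=\int_{-1}^1G_x\,dx$, where $G_x$ is a $\lambda$-observable centered on $[x-\varepsilon,x+\varepsilon]$ and $|G_x|\le1$. Then*
$$E\sup_{t\le1}\Bigl|\int_0^tG(h_s)\,ds\Bigr|^2\lesssim\varepsilon^{5/2}.$$

*Proof.* Let $a_p(\varepsilon)$ be the supremum of $\|P_1G\|_p$ over all such $G$ and $\lambda$. Cut $[-1,1]$ into $n$ blocks of length $2w$, where $w=1/n\ge\varepsilon$, and let $G^k$ be the integral over block $k$. Scaling changes the frequency to $\lambda\sqrt w$, so $\|P_{w^{3/2}}G^k\|_p\le wa_p(\varepsilon/w)$. By Lemma 2.2, $P_{w^{3/2}}G^k$ is centered on an interval of length $2Kw$, up to a negligible error. Lemma 2.3 gives, with a negligible error,
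$$\|P_{w^{3/2}}G\|_p\lesssim w^{1/2}a_2(\varepsilon/w)+w^{1-1/p}a_p(\varepsilon/w).\tag{3.6}$$

Suppose $a_p(\varepsilon)\lesssim\varepsilon^\alpha$ for all $p$, as is true for $\alpha=0$. Interpolation with Theorem 3.1 gives $a_2(\varepsilon)\lesssim\varepsilon^{\alpha/2+3/4}$. Take $w\asymp\varepsilon^{(3-2\alpha)/(5-2\alpha)}$ in (3.6) and let $p\to\infty$. This improves $\alpha$ to $3/(5-2\alpha)$. The iterates increase to $1$, so $a_2(\varepsilon)\lesssim\varepsilon^{5/4}$.

Now use (3.6) with $p=2$ and $w^{3/2}\le t/2$ comparable to $t$. When $t\le C\varepsilon^{3/2}$, use instead $\|G\|_2\le C\sqrt\varepsilon$, which follows from Lemma 2.3. By (2.6), for $t\le1$,
$$|\langle P_tG,G\rangle|\le\|P_{t/2}G\|_2\|P_{t/2}\check G\|_2\lesssim\frac{\varepsilon^{5/2}}{t+\varepsilon^{3/2}}.\tag{3.7}$$
Hence $E|\int_s^tG(h_u)\,du|^2\le C_\eta\varepsilon^{5/2-2\eta}|t-s|^{1+\eta}$ for small $\eta>0$. Dyadic chaining completes the proof. ∎

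## 4. Third order expansion

We now show that the two sides of (1.4) differ locally by a centered observable.

**Lemma 4.1.** *Let $t\in\{0,1,2,3\}$, $U=h_t(0)-B(-M)$ and $V=B(M)-h_t(0)$. For $|\xi_1|,|\xi_2|\le1$,*
$$Ee^{i\xi_1U+i\xi_2V}=\exp\Bigl(-M(\xi_1^2+\xi_2^2)-\frac{it}3(\xi_1^3-\xi_2^3)\Bigr)+O(e^{-cM^2}).$$

*Proof.* The case $t=0$ is clear. Write $\doteq$ for equality up to $O(e^{-cM^2})$, uniformly for bounded complex parameters. The exponentials below have $L^4$ norms at most $e^{CM}$, and such factors do not affect this relation. Put $\chi(\zeta)=Ee^{\zeta U}$.

By (L4), $(U,V)$ has the law of $(h_t(-M),-h_t(M))$. By (2.2), we may restrict these two maxima to within $M/2$ of $\mp M$. They then use independent halves of $B$, and (L2) applies. Reflection shows that $-V$ has the law of $U$. Thus
$$Ee^{\zeta U+\zeta'V}\doteq\chi(\zeta)\chi(-\zeta').\tag{4.1}$$

For $0<\theta\le1$, the density $e^{\theta(U+V)-2M\theta^2}$ adds a drift $2\theta$ on $[-M,M]$. By (2.2), we may add it on the whole line. By (L1), the process $\mathcal L(y,0;0,t)+2\theta y$ has the law of $\mathcal L(y,0;\theta t,t)+\theta^2t$. After a translation, the drifted $U$ therefore has the law of
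$$U+[B(-M)-B(-M-\theta t)]+2\theta M+\theta^2t.$$
The bracket is independent of $U$ once the maximum is restricted to $[-M,M]$. Together with (4.1), this gives
$$\chi(\zeta+\theta)\chi(-\theta)e^{-2M\theta^2}\doteq\chi(\zeta)\exp(\theta t\zeta^2+2\theta M\zeta+\theta^2t\zeta).$$

For $a(\zeta)=\chi(\zeta)e^{-M\zeta^2-t\zeta^3/3}$, this reads $a(\zeta+\theta)a(-\theta)\doteq a(\zeta)$. The mean $Eh_t(0)$ is both additive in $t$ and proportional to $t^{1/3}$, so it vanishes. Thus $a(0)=1$ and $a'(0)=0$. Taylor's formula gives
$$|a'(\zeta)|\le\theta e^{CM}+C\theta^{-1}e^{-cM^2},\qquad|\zeta|\le1.$$
Taking $\theta=e^{-cM^2/2}$, we get $a\doteq1$. Now apply (4.1). ∎

Let $(c_0,c_1,c_2,c_3)=(-\frac{11}6,3,-\frac32,\frac13)$, so that $\sum c_ke^{kz}=z+O(z^4)$. Put $r(y)=\nu([y,\infty))$ and $b=\int r(1-r)\,dy$. Let $e_\lambda(f)=e^{i\lambda f(0)}$ and $Q(f)=(\int\rho\,df)^2-2\|\rho\|_{L^2}^2$, and define
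$$\Xi_\lambda=\sum_{k=0}^3c_kP_ke_\lambda-\frac{i\lambda}4e^{-b\lambda^2}e^{i\lambda\int f\,d\nu}Q-\frac{(i\lambda)^3}{12}e_\lambda.$$

**Lemma 4.2.** *For $|\lambda|\le1$ and $M\ge1$, there is a $\lambda$-observable $G$, centered on $[-2M,2M]$, with $|G|\le2M|\lambda|$ and $\|\Xi_\lambda-G\|_1\le C(M\lambda^4+e^{-cM})$.*

*Proof.* Let $v=(\xi_2+\lambda r)1_{[-M,M]}$, so that $e^{i\lambda\int f\,d\nu}\bar F_M=e^{i\int v\,df}$. Since $\rho$ and $\nu$ are even,
$$\int v^2=M(\xi_1^2+\xi_2^2)-b\lambda^2,\qquad2\int\rho v=\xi_1+\xi_2.$$
Gaussian integration by parts gives
$$\bigl\langle e^{-b\lambda^2}e^{i\lambda\int f\,d\nu}Q,F_M\bigr\rangle=-(\xi_1+\xi_2)^2e^{-M(\xi_1^2+\xi_2^2)}.\tag{4.2}$$
The constants in (1.4) come from the identity
$$\frac{\xi_1^3-\xi_2^3}3=\frac\lambda4(\xi_1+\xi_2)^2+\frac{\lambda^3}{12}.$$
Put $z=-i(\xi_1^3-\xi_2^3)/3$. For $|\xi_1|,|\xi_2|\le1$ we have $|z|\le|\lambda|$, and Lemma 4.1 yields
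$$\langle\Xi_\lambda,F_M\rangle=e^{-M(\xi_1^2+\xi_2^2)}\Bigl(\sum c_ke^{kz}-z\Bigr)+O(e^{-cM^2})=O(\lambda^4+e^{-cM^2}).$$

Lemma 2.4 now bounds $R_{2M}\Pi_M\Xi_\lambda$, and (2.2) bounds $(1-\Pi_M)\Xi_\lambda$. Since $\sum c_k=0$, we have $|\Xi_\lambda|\le|\lambda|Y$ for a 0-observable $Y$ with an exponential moment. Take $G=(1-R_{2M})\Pi_M(\Xi_\lambda1_{Y\le M})$. ∎

For a bounded function $\varphi$ of compact support, let
$$\mathcal E_\varepsilon(g,t)=\int\varphi(x)\Bigl\{g(h_t)-g(h_{t_0})-\int_{t_0}^t\Bigl(\frac14g'(h^\varepsilon)Q_\varepsilon+\frac1{12}g'''(h)\Bigr)ds\Bigr\}dx.$$

**Theorem 4.3.** *Let $t_0=0$, $|\varphi|\le1_{[-1,1]}$, and $g(y)=e^{i\lambda y}$ with $|\lambda|\le1$. Then $E\sup_{t\le1}|\mathcal E_\varepsilon(g,t)|\lesssim\varepsilon^{1/4}$.*

*Proof.* Put $\tau=\varepsilon^{3/2}$ and $M=\log^2(1/\varepsilon)$. Evaluating $\tau^{-1}\Xi_{\lambda\sqrt\varepsilon}$ at $\varepsilon^{-1/2}h_s(x+\varepsilon\,\cdot)$ gives
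$$\tau^{-1}\sum c_kE[g(h_{s+k\tau}(x))\mid\mathcal F_s]-\tfrac14e^{-b\lambda^2\varepsilon}g'(h^\varepsilon)Q_\varepsilon-\tfrac1{12}g'''(h).$$
Integrate against $\varphi(x)\,dx\,ds$ and apply Lemma 4.2. By Theorem 3.3, the centered part contributes $\lesssim\tau^{-1}\varepsilon^{1/2}\varepsilon^{5/4}=\varepsilon^{1/4}$. The remainder contributes $\lesssim\tau^{-1}\varepsilon^2$.

To remove the conditional expectations, fix $k$ and set
$$D_s=\tau^{-1}\int\varphi\,\bigl(g(h_{s+k\tau})-E[g(h_{s+k\tau})\mid\mathcal F_s]\bigr)dx.$$
The integrand has $L^4$ norm at most $C\sqrt\varepsilon$. By (2.2) and (L2), its values at distance greater than $M\varepsilon$ have negligible covariance. Hence $E|D_s|^2\lesssim\varepsilon^{-1}$. Also, $D_s$ and $D_{s'}$ are orthogonal when $|s-s'|\ge3\tau$. The covariances of $\varepsilon D$ therefore satisfy the bound in (3.7), and the same chaining shows that $\int_0^tD_s\,ds$ contributes $\lesssim\varepsilon^{1/4}$.

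Since $\sum c_k=0$ and $\sum kc_k=1$, the integral $\tau^{-1}\int_0^t\sum c_kg(h_{s+k\tau}(x))\,ds$ differs from $g(h_t(x))-g(h_0(x))$ by at most a constant times the modulus of continuity of $h(x,\cdot)$ at $3\tau$. By (2.2), scaling and Kolmogorov's criterion, this modulus has mean $\lesssim\sqrt\varepsilon$. Finally, multiplying through by $e^{b\lambda^2\varepsilon}$ changes the bounded terms by $O(\varepsilon)$. ∎

## 5. Alternating quadratic variation

We now scale the time step to one. Let $X_j=h(0,j)$, $\Delta_j=X_j-X_{j-1}$, $\mu_3=E\Delta_1^3$ and $E_j=E[\,\cdot\mid\mathcal F_j]$. Define
$$C_k=\sum_{j\le k}e^{i\lambda X_{j-1}}(\Delta_j^3-\mu_3),\qquad J_k=\sum_{j\le k}Y_j,\qquad Y_j=(-1)^je^{i\lambda X_{j-1}}\Delta_j\frac{e^{i\lambda\Delta_j}-1}{i\lambda}.$$
For $\lambda=0$, we read $Y_j=(-1)^j\Delta_j^2$.

By [21], the partial sums $\Sigma_k$ of a stationary adapted sequence satisfy
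$$\Bigl\|\max_{k\le n}|\Sigma_k|\Bigr\|_2\le C\sqrt n\Bigl(\|\Sigma_1\|_2+\sum_{k\le n}k^{-3/2}\|E_0\Sigma_k\|_2\Bigr).\tag{5.1}$$
This applies to our sequences, which become stationary on multiplication by an independent uniform phase.

**Lemma 5.1.** *If $|\lambda|\le k^{-1/3}$, then $\|E_0C_k\|_2\le Ck^{0.81}$ and $\|E_0J_k\|_2\le Ck^{0.45}$.*

*Proof.* Let $2\le t\le k$. In this proof, $1/t$ replaces $\varepsilon$ in our conventions. By scaling Corollary 3.2, if $|G|\le1$ and $G$ is centered on an interval of length $M\ge1$, then
$$\|P_tG\|_2\lesssim(Mt^{-2/3})^{7/8}.\tag{5.2}$$
Call an observable *tame* if it is bounded by $K$ and depends only on $[-K,K]$, where $K$ is now a constant multiple of a power of $\log t$. By (2.2), the observables $E_0C_1$ and $E_0J_1$ are tame up to negligible errors. So is the image under $P_1$ of any tame observable. We omit these errors.

We have $E_0C_k=\sum_{t<k}P_t(e^{i\lambda f(0)}G_0)$, where $G_0$ is a tame 0-observable of mean zero. Replacing $e^{i\lambda f(0)}G_0$ by $G=e^{i\lambda f(-K)}G_0$ costs $\lesssim|\lambda|$. Let $I=[-K,K+t^{2/5}]$. Then $|R_IG|$ is the modulus of the conditional mean of $G_0$, given the increment across $I$. Gebelein's inequality for Gaussian maximal correlation gives $\|R_IG\|_2\lesssim t^{-1/5}$. Applying (5.2) to $(1-R_I)G$, we get $\|P_tG\|_2\lesssim t^{-1/5}$. This proves the first bound.

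For the second, we claim that every tame $G$ satisfies
$$(1-P_1)G=G'+\lambda G'',\tag{5.3}$$
with $G',G''$ tame and $G'$ centered.

First suppose $\lambda=0$, and take $M=2K+\log^2t$. For $s\in\{0,1\}$, (2.6) gives
$$\langle P_sG,F_M\rangle=E\bigl[\check G(B)e^{-i\xi_1(h_s(M)-h_s(-M))}\bigr].$$
By (2.2), outside an event of probability $Ce^{-cM^2}$, the increment in the exponent is $B(M/2)-B(-M/2)$ plus a variable independent of $B|_{[-M/2,M/2]}$. The expectation is therefore $\langle G,F_{M/2}\rangle$ times a factor that does not depend on $G$, with error $O(e^{-cM^2})$. Taking $G=1$ shows that the factors for $s=0$ and $s=1$ agree to the same accuracy when $|\xi_1|\le1$. Lemma 2.4 gives (5.3).

For general $\lambda$, apply this to $G_0=e^{-i\lambda f(0)}G$. Then $G'=e^{i\lambda f(-2M)}(1-P_1)G_0$ is centered on $[-2M,2M]$, up to a negligible error. It differs from $(1-P_1)G$ by at most
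$$CK|\lambda|\bigl(|f(0)-f(-2M)|+E_0|\Delta_1|\bigr).$$
Truncating and projecting this difference proves (5.3).

Two applications of (5.3), followed by (5.2), give
$$\|P_t(1-P_1)^2G\|_2\lesssim t^{-7/12}+\lambda^2\lesssim t^{-7/12}.$$
Now $E_0J_k=\sum_{t<k}(-P_1)^tG$ with $G=E_0J_1$. Insert the identity $4=(1-P_1)^2+(1+P_1)(3-P_1)$. The second part telescopes, and the first sums to at most $Ck^{0.45}$. ∎

**Lemma 5.2.** *There is a stationary ergodic sequence of square integrable martingale differences $d_j$ such that, uniformly for $|\lambda|\le n^{-1/3}$,*
$$\Bigl\|\max_{k\le n}\Bigl|J_k-\sum_{j\le k}(-1)^je^{i\lambda X_{j-1}}d_j\Bigr|\Bigr\|_2=o(\sqrt n).$$
*Moreover, $\kappa:=\|d_1\|_2$ is positive.*

*Proof.* For a fixed integer $m$, put
$$\theta_j=\frac1m\sum_{i=1}^mE_j(J_{j+i}-J_j),\qquad r_j=\frac1mE_j(J_{j+m}-J_j).$$
Then $E_{j-1}(Y_j+\theta_j-r_j)=\theta_{j-1}$. Hence
$$Y_j=(-1)^je^{i\lambda X_{j-1}}d_j^{m,\lambda}+\theta_{j-1}-\theta_j+r_j,\tag{5.4}$$
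where the $d_j^{m,\lambda}$ are stationary martingale differences, continuous in $\lambda$ in $L^2$.

The $\theta_j$ are bounded in $L^4$, so they contribute $o(\sqrt n)$. By Lemma 5.1, for $k,m\le n$,
$$\Bigl\|E_0\sum_{j\le k}r_j\Bigr\|_2\le C\min(km^{-0.55},k^{0.45}).$$
By (5.1), the $r_j$ contribute at most $C\sqrt n\,m^{-0.05}$. Taking $\lambda=0$ and $n\to\infty$ shows that $d_j^{m,0}$ is Cauchy in $L^2$. Let $d_j$ be its limit. The approximation follows by letting $n\to\infty$ and then $m\to\infty$, using Doob's inequality. Ergodicity follows from Corollary 3.2.

Suppose $\kappa=0$. Sum (5.4) over $j=1,2$ with $\lambda=0$, and let $m\to\infty$. Since $\theta_j$ is a function of $h_j$, and $r_j\to0$, we find that
$$\Delta_2^2-\Delta_1^2=(X_2-X_0)(X_2+X_0-2X_1)$$
is a function of $(h_0,h_2)$. Thus $(h_0,h_2)$ determines $X_1$ on $\{X_2\ne X_0\}$, an event of positive probability.

By (L4) and the Markov property, we can construct $h_0$ and $h_2$ from a Brownian $h_1$ using two independent sheets. Resample the bridge of $h_1$ on $[-\varepsilon,\varepsilon]$. This preserves the law of the triple, up to a common constant, and changes $X_1$ almost surely. By (2.2), (3.2) and (3.3), it leaves $(h_0,h_2)$ unchanged with probability tending to one as $\varepsilon\to0$. This is a contradiction. ∎

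Construct the $d_j$ from the rescaled field $n^{1/3}h(x+n^{-2/3}\,\cdot\,,\cdot/n)$, and let
$$W_n^x(t)=\kappa^{-1}n^{-1/2}\sum_{j\le nt}(-1)^jd_j.$$

**Lemma 5.3.** *The process $W_n^0$ converges stably to a standard Brownian motion $W$ independent of $(B,\mathcal L)$.*

*Proof.* The bracket of $W_n^x$ tends to $t$ by the ergodic theorem, and the Lindeberg condition holds by stationarity. Approximate $d_1$ in $L^2$ by bounded functions of the restrictions of $B$ and $S$ to bounded sets. By (L2), the conditional covariance of $d_1$ and its spatial translate, given $\mathcal F_0$, tends to zero in $L^1$ as the distance grows. The martingale central limit theorem therefore shows that, for finitely many distinct $x$, the $W_n^x$ converge to independent Brownian motions.

Let $\Phi$ be bounded and continuous with $E\Phi(W)=0$, and let $F$ be a square integrable function of $(B,\mathcal L)$. Put $a_n(x)=E[F\Phi(W_n^x)]$. These functions are equicontinuous in $x$, since spatial translations are strongly continuous isometries of $L^2$. Asymptotic orthogonality gives
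$$\limsup_n\sum_{i\le m}|a_n(x_i)|^2\le\|\Phi\|_\infty^2\|F\|_2^2$$
for any distinct $x_1,\dots,x_m$. Taking many points close to $0$ shows that $a_n(0)\to0$, as required. ∎

## 6. Convergence to the change of variable formulas

Define
$$\mathcal R_n(g,t)=n^{1/6}\Bigl(g(X(t))-g(X(t_0))-I_n(g',t)+\frac{\mu_3}{12}\int_{t_0}^tg'''(X(s))\,ds\Bigr).$$

**Theorem 6.1.** *Let $h_0=B$ and $t_0=0$, and let $g$ be smooth and periodic. Then $E\sup_{t\le T}|\mathcal E_\varepsilon(g,t)|\lesssim\varepsilon^{1/4}$ for every $T$. Moreover, $\mathcal R_n(g,\cdot)\to\frac\kappa2\int_0^\cdot g''(X)\,dW$ stably, jointly for finitely many $g$.*

*Proof.* For $g(y)=e^{i\lambda y}$ with $|\lambda|>1$, scaling changes the frequency to $\pm1$ and $\varepsilon$ to $\lambda^2\varepsilon$. The domain of integration becomes a union of $O(|\lambda|^5)$ unit boxes. Apply Theorem 4.3 to each box if $\lambda^2\varepsilon\le1$, and use the trivial bound $C|\lambda|^3$ otherwise. The resulting constant is polynomial in $\lambda$, so summing the Fourier series proves the first assertion.

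For the second, we may take $x=0$. Let $\Delta X_j=X(t_j)-X(t_{j-1})$, and let all sums run over $j\le2\lfloor nt/2\rfloor$. We have the exact identity
$$I_n(g',t)=\sum\frac{g'(X(t_{j-1}))+g'(X(t_j))}2\Delta X_j-\frac12\sum(-1)^j\bigl(g'(X(t_j))-g'(X(t_{j-1}))\bigr)\Delta X_j.$$
We have $E\sum\Delta X_j^4=O(n^{-1/3})$, and $X$ is Hölder continuous of every order below $1/3$. By Taylor's theorem, the first sum therefore equals
$$g(X(t))-g(X(0))+\frac{\mu_3}{12}\int_0^tg'''(X)\,ds+\frac1{12}\sum g'''(X(t_{j-1}))\Bigl(\Delta X_j^3-\frac{\mu_3}n\Bigr),$$
with an error that is $o(n^{-1/6})$ ucp.

For one Fourier mode, scaling turns the last sum into a multiple of $n^{-1}C_k$, and the alternating sum into a multiple of $n^{-2/3}J_k$, both at frequency $\lambda n^{-1/3}$. Cut the time interval into $O(1+|\lambda|^3)$ pieces so that Section 5 applies. By (5.1) and Lemma 5.1, the cubic sum is $O(n^{-0.19})=o(n^{-1/6})$. Lemma 5.2 then gives
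$$\mathcal R_n(g,t)-\frac\kappa2\int_0^tg''\bigl(X((\lceil ns\rceil-1)/n)\bigr)\,dW_n^0(s)\to0\quad\text{ucp}.\tag{6.1}$$
The expected suprema of the errors are bounded by a polynomial in $\lambda$, uniformly in $n$; when $n<|\lambda|^3$ this follows by bounding each summand. Dominated convergence extends (6.1) to $g$.

By Doob's inequality, the integrand in (6.1) can be replaced by a step process on a fixed fine partition, with an arbitrarily small error as $n\to\infty$. Lemma 5.3 completes the proof. ∎

**Corollary 6.2.** *Let $h_0\not\equiv-\infty$ be upper semicontinuous, with $h_0(y)\le C(1+|y|)$. Let $t_0>0$ and $g\in C^\infty(\mathbb R)$.*

(i) *For every $x$, we have $\mathcal R_n(g,\cdot)\to\frac\kappa2\int_{t_0}^\cdot g''(X)\,dW$ stably in $D_{\mathbb R}[t_0,\infty)$, where $W$ is a standard Brownian motion independent of $\mathcal L$. In particular, (1.2) and (1.3) hold.*

(ii) *For every bounded $\varphi$ of compact support, $\mathcal E_\varepsilon(g,\cdot)\to0$ ucp. That is, (1.4) holds.*

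*Proof.* Fix $T>t_0$. Both assertions on $[t_0,T]$ involve $h$ only on a compact set, where it is bounded. By localization, we may assume $g$ is periodic.

Let $f_R$ equal $h_{t_0}$ on $[-R,R]$, and continue it outside with the increments of one independent Brownian motion. By (L5), the law of $f_R-f_R(0)$ is absolutely continuous with respect to that of $B$. It is also independent of the landscape after $t_0$. Convergence in probability and stable convergence survive an absolutely continuous change of measure. Theorem 6.1 thus gives both limits for the evolution from $f_R-f_R(0)$. Adding $f_R(0)$ multiplies each Fourier mode by a factor of modulus one, so they also hold for the evolution from $f_R$.

By (2.1), $h_{t_0}$ and all the $f_R$ are bounded above by one random multiple of $1+|y|$. Another application of (2.1) confines all maximizers for our compact set to a random bounded interval, uniformly in large $R$. Hence the evolution from $f_R$ coincides with $h$ on that set for all large $R$, almost surely. This proves both assertions. ∎

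**Example 6.3.** Take $\nu=\delta_0$ and $\rho=\frac121_{[-1,1]}$, the midpoint rule in space. Then
$$Q_\varepsilon=\Bigl(\frac{h(x+\varepsilon,t)-h(x-\varepsilon,t)}{2\varepsilon}\Bigr)^2-\frac1\varepsilon.$$
In the sense of (1.4), $\partial_t(h^3)=\frac34\lim h^2Q_\varepsilon+\frac12$, whatever the initial profile.

**Example 6.4.** For real $\beta$, the exponential $Z=e^{\beta h}$ satisfies
$$\partial_tZ=\frac\beta4\lim_{\varepsilon\to0}ZQ_\varepsilon+\frac{\beta^3}{12}Z.$$
As with Riemann sums, a different kind of product can change the correction. Suppose $Q_\varepsilon$ is replaced by the product of the forward and backward difference quotients, with $\nu=\delta_0$. Then (4.2) holds with $4\xi_1\xi_2$ in place of $(\xi_1+\xi_2)^2$, and the same proof gives $\frac13$ in place of $\frac1{12}$.
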